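\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\G{\mathcal{G}}
\def\W{\mathcal{W}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title[Speed locking in space-time periodic media]{Speed locking and nonsmooth spreading shapes for a monostable free boundary problem in space-time periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{free boundary, space-time periodic media, spreading speed, mode locking, Wulff shape}

\begin{abstract}
We study the Fisher--KPP equation with a Stefan free boundary in $\R^N$, in a medium that is periodic in time and space. For $N=1$, Ding, Du and Liang proved that a spreading speed exists. We show that in every dimension the speeds are governed by resonance with the periods. In a generic smooth medium, the speed in each lattice direction is locked at a rational value, and it is a devil's staircase as a function of the Stefan coefficient. If $N\ge2$, no open piece of the boundary of the generic spreading shape is both differentiable and strictly convex. Moreover, every rational polytope with the origin in its interior is the exact spreading shape for an open set of media, with no logarithmic delay. The proofs rest on a strong comparison principle for weak solutions and on a quantization estimate that is uniform over all lattice directions.
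\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the long-time behavior of the free boundary problem
\begin{equation}\label{main}
\left\{\begin{array}{ll}
u_t=d\Delta u+u\,g(t,x,u),& x\in\Omega(t),\ t>0,\\[2pt]
u=0,\quad u_t=\mu|\nabla u|^2,& x\in\partial\Omega(t),\ t>0,\\[2pt]
u(0,x)=u_0(x),& x\in\R^N,
\end{array}\right.
\end{equation}
where $N\ge1$, $d$ and $\mu$ are positive constants, and $\Omega(t)=\{x:u(t,x)>0\}$. The free boundary may be singular when $N\ge2$, so solutions are understood in the weak sense recalled in Section~\ref{sec2}.

The growth rate $g$, which we call the \emph{medium}, belongs to the class $\G$ of functions in $C^\infty(\R\times\R^N\times[0,\infty))$ that are $\omega$-periodic in $t$, $L$-periodic in each $x_i$, and satisfy
\begin{equation}\label{kpp}
g(t,x,0)>0,\qquad g_u<0,\qquad \max_{t,x}g(t,x,M)<0\ \text{ for some }M>0.
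\end{equation}
The basic example is the logistic rate $a(t,x)-b(t,x)u$ with $a,b>0$. We give $\G$ the topology of $C^\infty$ convergence on compact sets. It is a $G_\delta$ subset of a Fr\'echet space, so its residual subsets are dense. For $g\in\G$, the equation $p_t=d\Delta p+p\,g(t,x,p)$ has a unique positive periodic solution $p$. We say that $u$ \emph{spreads} if $u-p\to0$ locally uniformly in $x$ as $t\to\infty$.

Problem \eqref{main} was proposed by Du and Lin \cite{DL} to describe an invading species with density $u$ and range $\Omega(t)$. In a homogeneous medium, a spreading range becomes round, and its radius is $c_*t-(N-1)\gamma_*\log t+O(1)$ with $c_*,\gamma_*>0$ \cite{DG,DMW,DMZ}. Liang and Zhen \cite{LZ} recently proved that it is eventually strictly convex. For one-dimensional media that are periodic in only one variable, the speed is determined by a semi-wave \cite{DGP,DLi,DM}. For media periodic in both variables and $N=1$, Ding, Du and Liang \cite{DDL} obtained the speed by Weinberger's method \cite{We}. They also showed that it is nondecreasing in $\mu$ and tends to the speed of the Cauchy problem as $\mu\to\infty$.

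That method gives no formula for the speed. It leaves open how the speed responds to the medium, and what shape the range takes when $N\ge2$. These are the questions studied here. We first record the expected extension of the existence theory to $\R^N$.

\begin{pro}\label{shape}
Let $g\in\G$ and $\mu>0$. For each unit vector $e$ there is $c(e)=c(e;g,\mu)>0$ such that the solution with $u_0=\theta\one_{\{x\cdot e<0\}}$, $\theta>0$, satisfies $t^{-1}\sup_{\Omega(t)}x\cdot e\to c(e)$. The speed is continuous in $(e,g,\mu)$ and nondecreasing in $g$ and $\mu$. Set
\[
\W:=\{x\in\R^N:\ x\cdot e\le c(e)\text{ for all }|e|=1\}.
\]
If $u_0\in C_c(\R^N)$ is nonnegative and $u$ spreads, then for every $\eps\in(0,1)$,
\[
(1-\eps)t\,\W\subset\Omega(t)\subset(1+\eps)t\,\W\quad\text{for all large }t.
\]
\end{pro}

We call $\W$ the \emph{spreading shape}. Except in Theorem~\ref{poly}, we rescale so that $\omega=L=1$. In the original variables, a rational speed thus means a rational multiple of $L/\omega$. We extend $c$ by $c(\xi)=|\xi|\,c(\xi/|\xi|)$. For $\xi\in\Z^N\setminus\{0\}$, $c(\xi)$ is the mean number of hyperplanes $\{x\cdot\xi=j\}$, $j\in\Z$, that the front crosses in one period.

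For the Cauchy problem with the same reaction, the spreading shape is a sublevel set of the Legendre transform of an analytic, convex and superlinear principal eigenvalue \cite{GF,Na,We}. It is therefore always strictly convex, with $C^1$ boundary. Our first theorem shows that the typical behavior of \eqref{main} is the opposite, for every finite $\mu$.

\begin{theo}\label{generic}
Fix $d,\mu>0$. There is a residual set of media $g\in\G$ with the following properties.
\begin{itemize}
\item[(i)] For each $\xi\in\Z^N\setminus\{0\}$, the speed $c(\xi)$ is rational, and it does not change under sufficiently small perturbations of $(g,\mu)$.
\item[(ii)] For each $\xi\in\Z^N\setminus\{0\}$, either $c$ is not differentiable at $\xi$, or $z:=\nabla c(\xi)$ belongs to $\Q^N$ and, for every $q\in\Z^N$,
\[
c(\xi+q/\ell)=z\cdot(\xi+q/\ell)\quad\text{for all large integers }\ell.
\]
\item[(iii)] If $N\ge2$, every nonempty relatively open subset of $\partial\W$ contains a line segment or a point at which $\W$ has more than one supporting hyperplane.
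\end{itemize}
\end{theo}

In the plane, (iii) says that flat edges and corners together are dense in $\partial\W$. This happens even for media arbitrarily close in $C^\infty$ to a homogeneous one.

Next we describe the dependence on $\mu$, writing $c_\mu(\xi)=c(\xi;g,\mu)$. For $N=1$ and $\xi=\pm1$ these are the speeds of \cite{DDL}.

\begin{theo}\label{stair}
{\rm(i)} Let $g\in\G$ be arbitrary and let $0<\mu_-<\mu<\mu_+$. There are $\delta>0$ and an integer $Q\ge1$ such that, for every $\xi\in\Z^N\setminus\{0\}$,
\[
c_{\mu_+}(\xi)-c_{\mu_-}(\xi)<\delta\quad\Longrightarrow\quad Q\,c_\mu(\xi)\in\Z .
\]

{\rm(ii)} For $g$ in a residual subset of $\G$ and every $\xi\in\Z^N\setminus\{0\}$, the function $\mu\mapsto c_\mu(\xi)$ is a devil's staircase. More precisely, it is positive, continuous and nondecreasing, and it tends to $0$ as $\mu\to0$. It takes each rational value of its range on an interval of positive length, and each irrational value exactly once.
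\end{theo}

It is essential in (i) that $\delta$ and $Q$ do not depend on $\xi$. This uniformity is what turns locking of speeds into information on the geometry of $\W$.

Finally, flat faces and corners can make up the whole boundary, in a stable way.

\begin{theo}\label{poly}
Let $d,\mu_0>0$, and let $P\subset\R^N$ be a convex polytope with rational vertices and with $0$ in its interior. There are periods $\omega,L$ and a smooth positive periodic function $a(t,x)$ with the following property. For all $(g,\mu)\in\G\times(0,\infty)$ close to $\big(a(t,x)(1-u),\mu_0\big)$, we have $\W=P$. Moreover, each spreading solution with $u_0\in C_c(\R^N)$ satisfies, for some constant $C$,
\begin{equation}\label{bounded}
(t-C)P\subset\Omega(t)\subset(t+C)P\quad\text{for all large }t.
\end{equation}
\end{theo}

Thus every convex body with $0$ in its interior can be approximated by stable spreading shapes of Fisher's equation. For these media, the logarithmic delay of \cite{DMZ,LZ} is absent in all directions.

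\begin{rem}
Condition \eqref{kpp} is stronger than the monostability hypothesis of \cite{DDL}. Genericity refers to the whole class $\G$, and we do not prove it within the logistic subclass. Theorem~\ref{generic}(iii) does not decide whether segments and corners are each dense.
\end{rem}

The closest earlier work known to us concerns the Hele-Shaw problem with a space-time periodic coefficient in the velocity law. Po\v{z}\'ar \cite{Po} proved homogenization for that problem and observed pinning of the effective velocity, and Palupi and Po\v{z}\'ar \cite{PP} gave numerical evidence of facets. Mode locking goes back to Arnold's work on circle maps \cite{Ar}, and it has been seen numerically for fronts in oscillating flows \cite{CTVV}. Nondifferentiability at rational directions is known in variational problems \cite{CGN,Ma}, but \eqref{main} has no such variational structure. For spatially periodic Cauchy problems, the regularity of the spreading shape is raised as a question in \cite{Duc}, and bistable speeds are prescribed in finitely many directions in \cite{DGi}. The construction behind Theorem~\ref{poly} is a moving version of Hedlund's fast channels \cite{He}. Related realizations of polytopes are known for rotation sets \cite{Kw} and for first order front equations \cite{JTY}.

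Our strategy is as follows. The time integral of $u$ solves an obstacle-type problem. We use it to bound the width of planar fronts uniformly in the direction, and to separate the free boundaries of ordered solutions without any regularity theory for these boundaries. If a speed is very close to a rational number, a mass estimate produces a front that nearly repeats itself. By separation, this front is an exact barrier for a slightly different medium, which gives Theorem~\ref{stair}(i). A perturbation supported near one point of the graph of a periodic front then makes any rational speed stable. Applying the uniform estimate to the vectors $\ell\xi+q$, $\ell\to\infty$, gives Theorem~\ref{generic}.

\smallskip
\noindent{\bf Outline of the paper:} Section~\ref{sec2} collects the basic facts and estimates. Proposition~\ref{shape} is proved in Section~\ref{sec3}. Section~\ref{sec4} contains the strong comparison principle and the quantization estimate. Theorems~\ref{generic} and \ref{stair} are proved in Section~\ref{sec5}, and Theorem~\ref{poly} in Section~\ref{sec6}.

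\section{Preliminaries}\label{sec2}

\subsection{Notations and basic facts}
Replacing $u$ by $\mu u/d$ turns \eqref{main} into the same problem with $\mu=d$ and with the medium
\[
g^\mu(t,x,s):=g(t,x,ds/\mu).
\]
The map $(g,\mu)\mapsto g^\mu$ is continuous, and for fixed $\mu$ it is a homeomorphism of $\G$. We therefore take $\mu=d$ unless stated otherwise, and write $c_g$ and $p_g$ for the speed and the periodic state.

The media in each argument below can be taken to satisfy, with common positive constants $a_0,\eta,M,K$,
\begin{equation}\label{const}
g\ge a_0\ \text{ for }u\le4\eta,\qquad g(t,x,M)<0,\qquad |g|+|(ug)_u|\le K\ \text{ for }u\le M.
\end{equation}
A constant is called \emph{universal} if it depends only on these and on $N,d$. All solutions take values in $[0,M]$. We write $g\le\tilde g$ if this inequality holds for $0\le u\le M$, and $g\prec\tilde g$ if $g<\tilde g$ for $0<u\le M$. Note that $g^{\mu_1}\prec g^{\mu_2}$ when $\mu_1<\mu_2$.

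The weak form of the problem is
\begin{equation}\label{weak}
E_t=d\Delta u+u\,g(t,x,u),\qquad u=(E-1)^+,\qquad 0\le E\le1+M,
\end{equation}
in the sense of distributions, with the enthalpy $E(t)$ weak-$*$ continuous in $t$. We use two classical facts.
\begin{itemize}
\item[(W1)] Each measurable $E(0)$ with values in $[0,1+M]$ determines a unique solution for $t\ge0$. A bounded subsolution and a bounded supersolution that are ordered initially remain ordered.
\item[(W2)] For each $\tau>0$, $u$ has a modulus of continuity on $[\tau,\infty)\times\R^N$ that depends only on $\tau$ and universal constants. It is smooth where it is positive.
\end{itemize}
For (W1) see \cite{Fr,DG} and \cite[Section 2]{DDG}. The duality proof of comparison given there uses only boundedness and the Lipschitz continuity of the reaction in $u$, so it allows dependence on $t$. For (W2) see \cite{DiB,Sa}.

It follows that, along a convergent sequence of media, solutions subconverge to a solution, locally uniformly for $u$ and weak-$*$ for each $E(t)$. If the initial enthalpies converge a.e., the limit is the solution with the limiting initial value.

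We need two kinds of barriers. Suppose that $E(t_0)\ge1$ in a ball $B$. If $v\ge0$ is a subsolution of $v_t=d\Delta v+vg(t,x,v)$ in $B$ that vanishes on $\partial B$, then $(1+v)\one_B$ is a subsolution of \eqref{weak}. Hence $u\ge v$ for $t\ge t_0$ if this holds at $t_0$. In particular, $\Omega(t)$ is nondecreasing. Next, for $|e|=1$ and $\kappa>0$, let
\begin{equation}\label{barrier}
\bar u=\min\big\{M,\ \big(\exp(\kappa(\rho(t)-x\cdot e))-1\big)^+\big\}.
\end{equation}
Then $(1+\bar u)\one_{\{\bar u>0\}}$ is a supersolution provided that
\begin{equation}\label{barriercond}
\kappa\rho'(t)\ge d\kappa^2+g(t,x,0)\quad\text{whenever }0\le\rho(t)-x\cdot e\le\kappa^{-1}\log(1+M).
\end{equation}
Indeed, this gives the differential inequality where $0<\bar u<M$, and also the free boundary inequality $\rho'\ge d\kappa$.

\subsection{Estimates for the time integral}
As is customary for Stefan problems (see \cite{DMW} for the present setting), we fix $t_0$ and put
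\[
w(t,x)=\int_{t_0}^tu\,ds,\qquad F(t,x)=\int_{t_0}^tu\,g(s,x,u)\,ds,\qquad \chi=E-u\in[0,1].
\]
Then $|F|\le Kw$, $\chi=1$ on $\{w>0\}$, and
\begin{equation}\label{obst}
w_t-d\Delta w=F-\chi+E(t_0).
\end{equation}
In particular $|\Delta w|\le C(1+w)$ at each time, with $C$ universal. The elliptic Harnack inequality gives
\begin{equation}\label{harnack}
\sup_{B_R(x_0)}(1+w(t,\cdot))\le C_R\inf_{B_R(x_0)}(1+w(t,\cdot)).
\end{equation}

Since $\Delta w=0$ a.e.\ on $\{w(t,\cdot)=0\}$, \eqref{obst} also shows that $E(t)=E(t_0)$ a.e.\ outside $\Omega(t)$. So the identity $E=(1+u)\one_{\{u>0\}}$ is preserved for lower semicontinuous initial data, which are the only data we use. It also holds for an entire solution (one defined for all $t\in\R$) whose enthalpy vanishes on each ball at all early times. In these cases $u$ determines $E$, and we refer to $u$ as the solution.

\begin{lem}\label{basic}
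There are universal positive constants $\delta_0,A_0,R_0$ with the following properties.
\begin{itemize}
\item[(i)] If $r\le1$, and $E(t_0)=0$ and $w(t_1,\cdot)\le\delta_0r^2$ in $B_r(x_0)$, then $u=0$ in $[t_0,t_1]\times B_{r/2}(x_0)$.
\item[(ii)] Given $T,R>0$, there is $T'$ such that $w(t_0+T,x_0)\ge A_0$ implies $u\ge2\eta$ in $[t_0+T',\infty)\times B_R(x_0)$.
\item[(iii)] If $u(t_0,\cdot)\ge\eta$ in $B_{R_0}(x_0)$, then $u(t,x_0)\ge\eta$ for all $t\ge t_0$. In particular, {\rm(ii)} applies with $T=A_0/\eta$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\kappa_0=1/(4Nd)$, and choose $\delta_0\le\kappa_0/4$ with $\delta_0\max g(\cdot,\cdot,0)\le1/2$. Then $w_t-d\Delta w\le-1/2$ on the part of $\{w>0\}$ in $[t_0,t_1]\times B_r(x_0)$. For $x_1\in B_{r/2}(x_0)$, the function $w-\kappa_0|x-x_1|^2$ is thus subcaloric where it is positive. It is nonpositive for $t=t_0$ and for $|x-x_1|=r/2$. Hence $w(t_1,x_1)=0$.

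(ii) Choose $R_0$ so that the first Dirichlet eigenvalue of $-d\Delta$ in $B_{R_0}$ is less than $a_0$, and the positive Dirichlet steady state of
\begin{equation}\label{dir}
v_t=d\Delta v+a_0v\big(1-v/(4\eta)\big)\quad\text{in }B_{R_0}
\end{equation}
exceeds $3\eta$ at the center. Set $A_0=C_{R_0}+M+1$. There are times $t_0+1\le t_1\le t_2\le t_0+T$ with $w(t_1,x_0)=A_0-1$ and $u(t_2,x_0)\ge1/T$. By \eqref{harnack}, $B_{R_0}(x_0)\subset\Omega(t_1)$. By (W2), $u(t_2,\cdot)$ lies above a small bump centered at $x_0$ that depends only on $T$. Comparison with \eqref{dir} gives $u(t,x_0)\ge2\eta$ for $t\ge t_0+T''(T)$.

It follows that $w(t,x_0)$ grows at least linearly. By \eqref{harnack}, $w\ge A_0$ throughout $B_R(x_0)$ after a time that depends only on $T$ and $R$. We now apply the preceding paragraph at each point of this ball.

(iii) The first eigenfunction of $B_{R_0}(x_0)$, normalized to have maximum $\eta$, is a stationary subsolution.
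\end{proof}

\subsection{Comparison of entire solutions}

\begin{lem}\label{slide}
Let $u,v$ be entire solutions for media $g\le\tilde g$. Suppose that $v$ is bounded below by a positive constant on the set $\{t\le t_0,\ u>v\}$. Then $u\le v$ for $t\le t_0$.
\end{lem}

\begin{proof}
Otherwise the supremum $\theta$ of $u/v$ over this set lies in $(1,\infty)$. Translate a maximizing sequence by elements of $\Z^{1+N}$ and pass to the limit. We obtain solutions $U,V$ with $U\le\theta V$ for $t\le t_*$, and $U=\theta V>0$ at some point $(t_*,x_*)$. At this point,
\[
0\ge(\partial_t-d\Delta)(\theta V-U)=U\big(\tilde g(t_*,x_*,V)-g(t_*,x_*,\theta V)\big)>0,
\]
which is impossible.
\end{proof}

A periodic solution $p_g$ with $\eta\le p_g\le M$ exists by monotone iteration. Lemma~\ref{slide} shows that every entire solution is at most $p_g$, and equals $p_g$ if its infimum is positive. Hence $p_g$ is unique and continuous in $g$. The lemma and the strong maximum principle give $p_g<p_{\tilde g}$ when $g\prec\tilde g$. By compactness, for each $g$ and $\eps>0$ there is $R$ such that
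\begin{equation}\label{back}
u\ge\eta\ \text{ in }[t-R,t]\times B_R(x)\quad\Longrightarrow\quad|u(t,x)-p_g(t,x)|\le\eps.
\end{equation}

\section{Existence of the spreading speeds and of the spreading shape}\label{sec3}

Fix a unit vector $e$. For a solution $u$, set
\[
X(t)=\sup\{x\cdot e:\ u(t,x)>0\},\qquad Y(t)=\inf\{x\cdot e:\ u(t,x)<\eta\}.
\]
We call $u$ \emph{planar} if $X$ and $Y$ are finite and
\begin{equation}\label{birk}
u(t,x+k)\ge u(t,x)\quad\text{for all }k\in\Z^N\text{ with }k\cdot e\le0 .
\end{equation}
This is the Birkhoff property used for plane-like minimizers in \cite{CL}, and it is preserved by the evolution. By \eqref{barrier} and Lemma~\ref{basic}(iii), there are universal constants $c_0,c_1,C>0$ and a universal integer $T_1$ such that, for $t\ge0$,
\begin{equation}\label{growth}
\begin{gathered}
X(s+t)\le X(s)+c_1t+C,\qquad Y(s+t)\ge Y(s)+c_0t-C,\\
u(s+T_1,x)\ge2\eta\quad\text{for }x\cdot e\le Y(s)+1 .
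\end{gathered}
\end{equation}

\begin{lem}\label{width}
There is a universal constant $C_0$ such that every planar solution satisfies $X(t)-Y(t)\le C_0$ for all large $t$.
\end{lem}

\begin{proof}
\emph{Step 1: There is a universal $R_1$ such that, for each integer $T\ge1$ and some $T'=T'(T)$,}
\[
X(t+T)\ge X(t)+R_1\quad\Longrightarrow\quad Y(t+T')\ge X(t).
\]
By \eqref{growth}, there are times $t=t_0<t_1<\dots<t_m\le t+T$ with $X(t_{i+1})\ge X(t_i)+2$ and $m\ge R_1/(2+c_1+C)-1$. Put $w_i=\int_{t_i}^{t_{i+1}}u\,ds$. Apply Lemma~\ref{basic}(i) at a point of $\Omega(t_{i+1})$ with $x\cdot e>X(t_i)+1$. It shows that $w_i>\delta_0$ somewhere in $\{x\cdot e\ge X(t)\}$. Fix a closed unit cube $D\subset\{X(t)-\sqrt N\le x\cdot e\le X(t)\}$. By \eqref{birk}, $\max_Dw_i>\delta_0$.

Suppose that $\sum_iw_i<A_0$ in the $1$-neighborhood of $D$. Then $w_i$ and $\Delta w_i$ are universally bounded there, so $w_i$ has a universal Lipschitz bound in $D$. Hence $\int_Dw_i\ge\delta_1$ for a universal $\delta_1>0$, and $m\delta_1\le A_0$. This is false if $R_1$ is large. So Lemma~\ref{basic}(ii) applies at a point near $D$. It gives $u(t+T',\cdot)\ge2\eta$ on a unit cube contained in $\{x\cdot e\ge X(t)\}$, and the claim follows from \eqref{birk}.

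\emph{Step 2: Conclusion.} Fix $T$ with $c_0T-C\ge R_1+1$, and let $\Lambda=X-Y\ge0$. At each time $t$, either $\Lambda(t+T)\le\Lambda(t)-1$ or $\Lambda(t+T')\le c_1T'+C$. Thus $\Lambda\le c_1T'+C$ eventually, along a sequence of times with bounded gaps. The remaining times are controlled by \eqref{growth}.
\end{proof}

A \emph{front} is an entire planar solution with $X(t)-Y(t)\le C_0$ for all $t$. Translates of a planar solution by elements of $\Z^{1+N}$, with times tending to infinity and $Y(0)$ bounded, subconverge to a front. A sequence of fronts in a fixed direction subconverges to a front, to $0$, or to the periodic state. By \eqref{growth} and \eqref{back}, a front satisfies $u-p_g\to0$ uniformly as $x\cdot e-Y(t)\to-\infty$.

Let $u^-$ and $u^+$ be the solutions with initial values $\phi^-=\eta\one_{\{x\cdot e<0\}}$ and $\phi^+=M\one_{\{x\cdot e<0\}}$, and denote their positions by $X^\pm,Y^\pm$.

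\begin{lem}\label{speed}
The ratios $Y^-(t)/t$ and $X^+(t)/t$ have a common limit $c_g(e)>0$ as $t\to\infty$, uniformly in $e$. The limit is continuous in $(g,e)$ and nondecreasing in $g$. For every planar solution, $X(t)/t$ and $Y(t)/t$ tend to $c_g(e)$ as $t\to\infty$. For a front, the same holds as $t\to-\infty$.
\end{lem}

\begin{proof}
Compare a planar solution with lattice translates of $u^\pm$. For integers $s$ and for $t\ge0$, this gives
\begin{equation}\label{subadd}
Y(s+t)\ge Y(s)+Y^-(t)-1,\qquad X(s+t)\le X(s)+X^+(t)+1 .
\end{equation}
By Fekete's lemma and \eqref{growth}, the limits $c^-=\lim Y^-(t)/t$ and $c^+=\lim X^+(t)/t$ exist, and $c_0\le c^-\le c^+\le c_1$.

\emph{Step 1: $c^-=c^+$.} Suppose that $c^-<\gamma<\gamma'<c^+$. Translate $u^+$ along integers at which $X^+(t)-\gamma't$ attains a new maximum over the integers. Translate $u^-$ along integers at which $Y^-(t)-\gamma t$ attains a new minimum. In the limit we obtain fronts $U$ and $V$ with
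\[
X_U(t)\le\gamma't+C,\qquad Y_V(t)\ge\gamma t-C\qquad\text{for }t\le0 .
\]
For any $k\in\Z^N$, we have $V\ge\eta$ on $\{U(t,\cdot-k)>0\}$ when $t$ is very negative. Lemma~\ref{slide} and comparison give $U(0,\cdot-k)\le V(0,\cdot)$. This is absurd when $k\cdot e$ is large.

The common limit does not depend on the choice of $\eta$ and $M$, since $c^-$ involves only $\eta$ and $c^+$ only $M$. It is nondecreasing in $g$ by comparison. The last two assertions of the lemma follow from \eqref{subadd}.

\emph{Step 2: Continuity and uniformity.} Let $(g_i,e_i)\to(g,e)$ and fix an integer $n$. By \eqref{birk}, a bound for $X$ or $Y$ can be checked on a single unit cube. For large $i$, the last line of \eqref{growth} and Lemma~\ref{basic}(i) therefore give, respectively,
\[
Y_i^-(n+T_1)\ge Y^-(n)-C,\qquad X_i^+(n)\le X^+(n)+C,
\]
with $C$ universal. Iterate \eqref{subadd} and then let $n\to\infty$. We find that $Y_i^-(t_i)/t_i$ and $X_i^+(t_i)/t_i$ tend to $c_g(e)$ for every sequence $t_i\to\infty$. This proves both claims.
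\end{proof}

\begin{proof}[Proof of Proposition~\ref{shape}]
Take $M\ge\sup u_0$. Only the inclusions remain to be proved. The outer one follows from comparison with translates of $u^+$ and the uniformity in Lemma~\ref{speed}.

For the inner one we follow the idea of \cite{We}. Take a smooth convex body $B\subset\operatorname{int}\W$ that contains $(1-\eps)\W$ in its interior. By Lemma~\ref{speed} and \eqref{growth}, there is an integer $m$ such that, for all $e$,
\begin{equation}\label{mstep}
u^-(m,x)\ge2\eta\quad\text{whenever }x\cdot e\le1+m\max_{z\in B}z\cdot e .
\end{equation}
We claim that, for large $R$, the solution $u_R$ with initial value $\eta\one_{\operatorname{int}RB}$ satisfies $u_R(m,\cdot)\ge\eta$ on $(R+m)B$.

Otherwise $u_{R_i}(m,y_i+mz_i)<\eta$ for some $R_i\to\infty$, $y_i\in R_iB$ and $z_i\in B$. The set $R_iB$ contains a ball that has $y_i$ on its boundary and whose radius tends to infinity. After lattice translations and passage to a subsequence, $y_i\to y$, $z_i\to z$, and these balls converge to a half-space $\{x\cdot e<y\cdot e\}$. Then \eqref{mstep} gives $\liminf u_{R_i}(m,y_i+mz_i)\ge2\eta$, a contradiction.

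A spreading solution exceeds $\eta$ on $RB$ at some integer time, by Lemma~\ref{basic}(ii). Iterating the claim and using the monotonicity of $\Omega(t)$ finishes the proof.
\end{proof}

\section{Strong comparison and quantization of the speeds}\label{sec4}

\subsection{Separation of free boundaries}
The next lemma takes the place of Hopf's lemma. Its proof adapts the quadratic barrier used by Caffarelli \cite{Ca} for the obstacle problem, and it applies equally at regular and singular free boundary points.

\begin{lem}\label{sep}
Let $u\le v$ be solutions for media $g\le\tilde g$ on an open time interval containing $[t_0,t_1]$, with $u<v$ wherever $u>0$. Suppose that the enthalpy of $u$ vanishes near $x_0$ at time $t_0$, and that $v(t_1,x_0)=0$. Then $u=0$ in $[t_0,t_1]\times B_r(x_0)$ for some $r>0$.
\end{lem}

\begin{proof}
Let $w,F$ and $\tilde w,\tilde F$ be the time integrals from $t_0$ associated with $u$ and $v$. Put $z=\tilde w-w\ge0$. Then $z>0$ on $\{w>0\}$, and $F-\tilde F\le Kz$. Positivity persists in time, so $w(t_1,x_0)=\tilde w(t_1,x_0)=0$. Choose $r$ so that $E(t_0)=0$ and $w(t_1,\cdot)\le1/(8K)$ in $B_{2r}(x_0)$. With $\kappa_0=1/(4Nd)$, consider in $[t_0,t_1]\times\overline{B_r(x_0)}$ the function
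\[
\Psi(t,x)=(1+\eps)\,w(t,x+y)-\tilde w(t,x)-\eps\kappa_0|x-x_0|^2 .
\]

Clearly $\Psi\le0$ at $t=t_0$. For $y=0$ and $|x-x_0|=r$, we have $\Psi=\eps w-z-\eps\kappa_0r^2$. On the compact part of this lateral boundary where $w\ge\kappa_0r^2/2$, the function $z$ has a positive lower bound. Fix $\eps\in(0,1)$ so that $\eps w\le z$ there. Then $\Psi\le-\eps\kappa_0r^2/2$ on the whole lateral boundary when $y=0$. Hence $\Psi\le0$ there for all small $|y|$.

Below, $o(1)$ denotes terms that tend to $0$ uniformly as $y\to0$. On $\{\Psi>0\}$ we have $w(t,x+y)>0$ and $z\le\eps w+o(1)$. On this set, \eqref{obst} gives
\begin{align*}
\Psi_t-d\Delta\Psi&\le(1+\eps)\big(F(t,x+y)-1\big)-(\tilde F-1)+\eps/2\\
&\le-\eps/2+\eps Kw+Kz+o(1)\\
&\le-\eps/2+2\eps Kw+o(1)\le-\eps/4+o(1).
\end{align*}
The maximum principle yields $\Psi\le0$ for all small $|y|$. At $(t_1,x_0)$ this reads $w(t_1,x_0+y)=0$, which proves the lemma.
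\end{proof}

By \eqref{growth}, there is a universal integer $T_0$ such that every front satisfies $Y(t)\ge X(t-T_0)+1$. For the rest of this section we put $T=T_0+2$.

\begin{lem}\label{open}
Let $u_i$ be fronts, in arbitrary directions, for media $g_i\to g$. Let $v_i$ be entire solutions for media $\tilde g_i\to\tilde g\ge g$. Suppose that $u_i\to u$ and $v_i\to v$ locally uniformly. Suppose also that, on an open time interval $I$, we have $u\le v$, with strict inequality wherever $u>0$. Then, on each compact subset of $\{(t,x):[t-T_0,t]\subset I\}$, we have $u_i\le v_i$ for all large $i$.
\end{lem}

\begin{proof}
It suffices to argue near one point $(t_1,x_0)$. The assertion is clear if $u<v$ there, so assume that $u=v=0$ there. Put $t_0=t_1-T_0$. For large $i$ we have $u_i(t_1,x_0)<\eta$, and hence $x_0\cdot e_i\ge Y_i(t_1)\ge X_i(t_0)+1$. So the enthalpies of $u_i$ and $u$ vanish in $B_1(x_0)$ at time $t_0$.

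By Lemma~\ref{sep}, $u=0$ in $[t_0,t_1]\times B_r(x_0)$ for some $r\le1$. For small $\tau>0$ and large $i$, it follows that
\[
\int_{t_0}^{t_1+\tau}u_i\,ds\le M\tau+o(1)\le\delta_0r^2\quad\text{in }B_r(x_0).
\]
Lemma~\ref{basic}(i) shows that $u_i=0$ in $[t_0,t_1+\tau]\times B_{r/2}(x_0)$.
\end{proof}

For strictly ordered media, an approximate ordering of fronts becomes exact after a fixed time.

\begin{lem}\label{gain}
Let $g\prec\tilde g$. There is $\delta_*\in(0,M)$, independent of the direction, with the following property. If $u$ and $v$ are fronts for $g$ and $\tilde g$, and $u\le v+\delta_*$ in $[0,T]\times\R^N$, then $u\le v$ for $t\ge T$.
\end{lem}

\begin{proof}
Otherwise there are fronts with $u_i\le v_i+1/i$ in $[0,T]\times\R^N$ and $u_i(T-1,x_i)>v_i(T-1,x_i)$. After lattice translations we may assume that $x_i$ is bounded, and that $u_i\to u$ and $v_i\to v$. Then $u\le v$ for $0<t<T$. At a point of this strip where $u=v>0$, we would have
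\[
0\ge(\partial_t-d\Delta)(v-u)=u\,(\tilde g-g)(t,x,u)>0 .
\]
So Lemma~\ref{open} applies with $I=(0,T)$, and it contradicts the choice of $x_i$.
\end{proof}

\subsection{Fronts in lattice directions}
Let $\xi\in\Z^N$ be primitive, that is, let its entries be coprime, and put $e=\xi/|\xi|$. By \eqref{birk}, planar solutions are functions on the cylinder
\[
\Pi=\R^N/\{k\in\Z^N:k\cdot\xi=0\}.
\]
In $\Pi$, the slab $\{0<x\cdot e<r\}$ has volume $r|\xi|$. Given integers $n\ge1$ and $j$, choose $k\in\Z^N$ with $k\cdot\xi=j$, and define
\[
Su(t,x)=u(t+n,x+k).
\]
This operator maps fronts to fronts. By Lemma~\ref{speed}, the position of $S^\ell u$ at a fixed time is
\begin{equation}\label{drift}
\ell\,\big(nc_g(\xi)-j\big)/|\xi|+o(|\ell|)\quad\text{as }\ell\to\pm\infty .
\end{equation}

\begin{lem}\label{mono}
If $nc_g(\xi)>j$, there is a front with $Su\ge u$. If $nc_g(\xi)<j$, there is a front with $Su\le u$.
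\end{lem}

\begin{proof}
Let $S$ act on initial values through the solutions they generate. In the first case $S^m\phi^-\ge\phi^-$ for some $m\ge1$. Then $\psi=\max_{0\le\ell<m}S^\ell\phi^-$ satisfies $S\psi\ge\psi$. The solution starting from $\psi$ is planar and satisfies $Su\ge u$, and its translates subconverge to the required front. In the second case we use $\phi^+$ and a minimum.
\end{proof}

\begin{lem}\label{near}
Let $g\prec\tilde g$. There is $\gamma>0$ such that, for all primitive $\xi$ and all integers $n\ge1$ and $j$:
\begin{itemize}
\item[(a)] if $0<nc_{\tilde g}(\xi)-j<\gamma$, then $nc_g(\xi)\le j$;
\item[(b)] if $0<j-nc_g(\xi)<\gamma$, then $nc_{\tilde g}(\xi)\ge j$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $n\ge T$, since the general case follows on replacing $(n,j)$ by $(Tn,Tj)$ and $\gamma$ by $\gamma/T$. We first prove (a).

\emph{Step 1: If $\gamma$ is small, there is a front $v$ for $\tilde g$ with}
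\begin{equation}\label{almost}
v\le Sv\le v+\delta_*\quad\text{in }[0,T]\times\R^N .
\end{equation}
Take a front with $Sv\ge v$. Put $\theta=\delta_*/(2M)$ and $\Theta=\min\{v/p_{\tilde g},1-\theta\}$. This function vanishes for $x\cdot e\ge X(t)$, and it equals $1-\theta$ for $x\cdot e\le Y(t)-R$ if $R$ is large. The numbers
\[
J_\ell=\int_0^T\!\!\int_\Pi\big(S^{\ell+1}\Theta-S^\ell\Theta\big)\,dx\,dt
\]
are nonnegative. By \eqref{drift} and the formula for the volume of a slab,
\[
\sum_{\ell=0}^{m-1}J_\ell=\int_0^T\!\!\int_\Pi(S^m\Theta-\Theta)\le mT\big(nc_{\tilde g}(\xi)-j\big)+o(m).
\]
Note that the factor $|\xi|$ has cancelled. Hence $J_\ell\le T\gamma$ for some $\ell$, and after replacing $v$ by $S^\ell v$ we have $J_0\le T\gamma$.

By (W2), $S\Theta-\Theta$ has a modulus of continuity independent of $\xi$, $n$ and $k$. Also, every open ball of radius $1/2$ embeds in $\Pi$. So we can choose $\gamma$, independently of $\xi$, $n$ and $j$, such that $J_0\le T\gamma$ forces $S\Theta-\Theta\le\theta$ in $[0,T]\times\R^N$. Since $Sv\le p_{\tilde g}$, we obtain
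\[
Sv/p_{\tilde g}\le S\Theta+\theta\le v/p_{\tilde g}+2\theta,
\]
and \eqref{almost} follows.

\emph{Step 2: The front $v$ is a barrier for $g$.} Let $u$ be a front for $g$. Since $u\le p_g<p_{\tilde g}$, we can translate $u$ backward so that $u\le Sv$ at $t=0$. Then $u\le Sv\le v+\delta_*$ in $[0,T]\times\R^N$. By Lemma~\ref{gain}, $u\le v$ at $t=n$. In other words, $Su\le Sv$ at $t=0$. The argument can now be repeated with $Su$ in place of $u$ and with the same $v$. By induction, $S^\ell u\le Sv$ at $t=0$ for all $\ell\ge0$. By \eqref{drift}, $nc_g(\xi)\le j$.

\emph{Step 3: Proof of {\rm(b)}.} The argument of Step 1, applied to a front for $g$ with $Su\le u$, gives a front with $Su\le u\le Su+\delta_*$ in $[0,T]\times\R^N$. Choose a front $v$ for $\tilde g$ with $Su\le v$ at $t=0$. Then $u\le v+\delta_*$ in $[0,T]\times\R^N$, so Lemma~\ref{gain} gives $Su\le Sv$ at $t=0$. By induction, $Su\le S^\ell v$ at $t=0$ for all $\ell\ge0$. Hence $nc_{\tilde g}(\xi)\ge j$.
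\end{proof}

\begin{pro}\label{quant}
Let $g_-\prec g\prec g_+$. There are $\delta>0$ and an integer $Q\ge1$ such that, for every $\xi\in\Z^N\setminus\{0\}$,
\[
c_{g_+}(\xi)-c_{g_-}(\xi)<\delta\quad\Longrightarrow\quad Q\,c_g(\xi)\in\Z .
\]
\end{pro}

\begin{proof}
By homogeneity we may take $\xi$ primitive. Let $\gamma$ be admissible in Lemma~\ref{near} for both pairs $(g_-,g)$ and $(g,g_+)$. Fix an integer $Q_0>2/\gamma$, and put $\delta=\gamma/(2Q_0)$ and $Q=Q_0!$. By Dirichlet's theorem, there are integers $1\le n\le Q_0$ and $j$ with $|nc_g(\xi)-j|<\gamma/2$.

If $nc_g(\xi)>j$, then $0<nc_{g_+}(\xi)-j<\gamma$, and (a) gives $nc_g(\xi)\le j$. If $nc_g(\xi)<j$, then $0<j-nc_{g_-}(\xi)<\gamma$, and (b) gives $nc_g(\xi)\ge j$. Both cases are contradictory, so $c_g(\xi)=j/n$.
\end{proof}

\section{Proof of Theorems~\ref{generic} and \ref{stair}}\label{sec5}

We keep the notation $\xi,e,n,j,k,S$ of Section~\ref{sec4}. A medium $g$ is called \emph{locked} in the direction $\xi$ if $\hat g\mapsto c_{\hat g}(\xi)$ is constant near $g$. The locked media form an open set $\mathcal L_\xi$. For a small constant $s>0$, monotonicity of the speed gives
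\begin{equation}\label{sandwich}
c_{g+s}(\xi)=c_g(\xi)\quad\Longrightarrow\quad g+s'\in\mathcal L_\xi\ \text{ for }0<s'<s .
\end{equation}

\begin{lem}\label{robust}
Let $g\le\tilde g$, and let $u$ be a front for $g$ with $Su\ge u$. Suppose that $Su\not\equiv u$, or that $g<\tilde g$ at some point $(t,x,u(t,x))$ with $u(t,x)>0$. Then $c_{\hat g}(\xi)\ge j/n$ for all $\hat g$ near $\tilde g$.
\end{lem}

\begin{proof}
\emph{Step 1: For every front, $\Omega(t)$ is connected.} Let $D$ be a component of $\Omega(t_1)$ other than the one containing $\{x\cdot e<Y(t_1)\}$. Choose $t_0$ with $X(t_0)<Y(t_1)$. The front vanishes on the parabolic boundary of $(t_0,t_1]\times D$, is bounded, and satisfies $u_t-d\Delta u\le Ku$ where it is positive. Hence it vanishes in this cylinder, a contradiction.

\emph{Step 2: If $V\ge Su$ is an entire solution for $\tilde g$, then $V>u$ wherever $u>0$.} Suppose that $V=u>0$ at $(t_1,x_1)$. By Step 1 and the monotonicity of $\Omega(t)$, every point of $\{u>0,\ t\le t_1\}$ can be reached from $(t_1,x_1)$ by a path in $\{u>0\}$ along which $t$ does not increase. The strong maximum principle gives $V=u$ on this set. There we then have $Su=u$ and $g(t,x,u)=\tilde g(t,x,u)$.

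For $t\le t_1$, the set $\{u(t,\cdot)>0\}$ is thus open and closed in the connected set $\{Su(t,\cdot)>0\}$. So $Su=u$ for $t\le t_1$, and by uniqueness for all $t$. By this invariance, $g(t,x,u)=\tilde g(t,x,u)$ on all of $\{u>0\}$. This contradicts the hypothesis.

\emph{Step 3: Sliding.} Suppose that $g_i\to\tilde g$ and $c_{g_i}(\xi)<j/n$. Let $v_i$ be fronts for $g_i$ with $Sv_i\le v_i$. Put
\[
\sigma(t,x)=x\cdot e-(k\cdot e)\,t/n,
\]
so that $S\sigma=\sigma$. Fix $x_0$ with $u(0,x_0)>0$. Choose $R>|\sigma(0,x_0)|$ so large that
\begin{itemize}
\item $u=0$ on $\{t\le0,\ \sigma\ge R\}$;
\item every front $v$ with $Sv\le v$ and $v(0,x_0)>0$ satisfies $v\ge\eta$ on $\{t\le0,\ \sigma\le-R\}$.
\end{itemize}
For $-n\le t\le0$ this is possible by \eqref{growth} and the bound on the width. It extends to earlier times because $Su\ge u$ and $Sv\le v$. For the same reason, if $u\le v$ on
\[
Z=\{-n\le t\le0,\ |\sigma|\le R\},
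\]
then $u\le v$ on $\{t\le0,\ |\sigma|\le R\}$. The set $Z$ is compact in $\R\times\Pi$.

By Step 2, $u<p_{\tilde g}$ on $Z$, so $u<p_{g_i}$ on $Z$ for large $i$. By \eqref{drift}, $S^\ell v_i\to p_{g_i}$ uniformly on $Z$ as $\ell\to-\infty$, while $S^\ell v_i=0$ on $Z$ for large $\ell$. After replacing $v_i$ by a suitable $S^\ell v_i$, we may therefore assume that
\begin{equation}\label{last}
u\le v_i\ \text{ holds on }Z,\qquad u\le Sv_i\ \text{ fails somewhere on }Z .
\end{equation}

A subsequence of $v_i$ converges to an entire solution $v$ for $\tilde g$. For $t\le0$, the inequality $u>v$ can hold only where $\sigma<-R$, and there $v\ge\eta$. Lemma~\ref{slide} and comparison give $u\le v$ for all $t$. Hence $Sv\ge Su$, and Step 2 shows that $Sv>u$ wherever $u>0$. By Lemma~\ref{open}, $u\le Sv_i$ on $Z$ for large $i$. This contradicts \eqref{last}.
\end{proof}

\begin{lem}\label{tongue}
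If $c_g(\xi)=j/n$, then $g$ is a limit of media in $\mathcal L_\xi$ whose speed at $\xi$ is $j/n$.
\end{lem}

\begin{proof}
By \eqref{sandwich}, we may assume that
\begin{equation}\label{strict}
c_{g-s}(\xi)<j/n<c_{g+s}(\xi)\quad\text{for all small }s>0 .
\end{equation}

\emph{Step 1: For each $\alpha\in(0,p_g(0,0))$, there is a front $u_\alpha$ for $g$ with $Su_\alpha=u_\alpha$ and $u_\alpha(0,0)=\alpha$.} Let $v_s$ be a front for $g+s$ with $Sv_s\ge v_s$. By \eqref{drift}, $S^\ell v_s(0,0)$ increases from $0$ to $p_{g+s}(0,0)$ as $\ell$ runs through $\Z$. We may thus assume that $v_s(0,0)\le\alpha<Sv_s(0,0)$.

Let $u_\alpha$ be a subsequential limit as $s\to0$. It is neither $0$ nor $p_g$, so it is a front, and $Su_\alpha\ge u_\alpha$. Lemma~\ref{robust} with $\tilde g=g$, together with the first inequality in \eqref{strict}, forces $Su_\alpha=u_\alpha$. Consequently $u_\alpha(0,0)=\alpha$.

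\emph{Step 2: Perturbation.} Let $U$ be one of these fronts. It is invariant under $S$ and periodic in the directions orthogonal to $\xi$. So it takes only finitely many values at the points of $\Z^{1+N}$ in any strip $|\sigma|\le R$. Its values at lattice points are $0$ for large $\sigma$, and they tend to $p_g(0,0)$ as $\sigma\to-\infty$. Therefore $U(\Z^{1+N})$ has countable closure. Choose $\alpha\in(0,p_g(0,0))$ outside this closure.

Since $U$ is uniformly continuous, there is a smooth function $\beta(t,x,u)\ge0$, periodic in $(t,x)$ and compactly supported in $u$, such that
\[
\beta(0,0,\alpha)>0,\qquad\beta(t,x,U(t,x))\equiv0 .
\]
For small $\eps>0$, $\tilde g=g+\eps\beta$ belongs to $\G$. The function $U$ is still a front for $\tilde g$, so $c_{\tilde g}(\xi)=j/n$. Lemma~\ref{robust}, applied to $u_\alpha$, gives $c_{\tilde g-s}(\xi)\ge j/n$ for small $s>0$, and equality holds by monotonicity. By \eqref{sandwich}, $\tilde g-s\in\mathcal L_\xi$ for all small $s>0$. Since $\eps$ and $s$ are arbitrarily small, the lemma follows.
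\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
\emph{Step 1: Proof of {\rm(i)}.} Let $\xi$ be primitive, $g\in\G$, and $s_0>0$ small. The continuous function $s\mapsto c_{g+s}(\xi)$ is either constant on $[0,s_0]$ or takes a rational value there. By \eqref{sandwich} and Lemma~\ref{tongue}, the open set $\mathcal L_\xi$ is therefore dense. If $g\in\mathcal L_\xi$, then $c_g(\xi)$ is rational, by Proposition~\ref{quant} with $g_\pm=g\pm s$. Perturbations of $\mu$ are covered by the continuity of $(g,\mu)\mapsto g^\mu$.

\emph{Step 2: Proof of {\rm(ii)}.} Let $\mathcal D_\xi$ be the set of media whose speed is differentiable at $\xi$. The boundary of a closed set is nowhere dense, so
\[
\G_*=\bigcap_{\xi\text{ primitive}}\big(\mathcal L_\xi\setminus\partial\overline{\mathcal D_\xi}\big)
\]
is residual. The sets $\mathcal L_\xi$ and $\mathcal D_\xi$ depend only on the direction of $\xi$, so we now allow any $\xi\in\Z^N\setminus\{0\}$.

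Let $g\in\G_*\cap\mathcal D_\xi$ and $z=\nabla c_g(\xi)$. Then $\mathcal D_\xi$ is dense in a neighborhood of $g$ on which the speed at $\xi$ is constant. Hence there are $g_\pm\in\mathcal D_\xi$ with $g_-\prec g\prec g_+$ and $c_{g_\pm}(\xi)=c_g(\xi)$. The functions $c_{g_-}\le c_g\le c_{g_+}$ touch at $\xi$, so all three have gradient $z$ there. By homogeneity, $z\cdot\xi=c_g(\xi)$ and, for $q\in\Z^N$,
\[
c_{g_\pm}(\ell\xi+q)=\ell c_g(\xi)+z\cdot q+o(1)\quad\text{as }\ell\to\infty .
\]
Thus Proposition~\ref{quant} applies, with one and the same $Q$, to $\xi$ and to $\ell\xi+q$ for all large $\ell$. The numbers $Q\big(c_g(\ell\xi+q)-\ell c_g(\xi)\big)$ are then integers, and they converge to $Qz\cdot q$. So they equal $Qz\cdot q$ for large $\ell$, and $Qz\in\Z^N$. This proves (ii).

\emph{Step 3: Proof of {\rm(iii)}.} Let $g\in\G_*$. Suppose that a nonempty relatively open set $\Gamma\subset\partial\W$ contains no segment, and that each of its points has a unique outer unit normal. A face of $\W$ that meets $\Gamma$ is then a single point. Faces depend upper semicontinuously on the normal. So there is an open cone $\mathcal C$ such that, for each $\zeta\in\mathcal C$, the face with normal $\zeta$ is a single point $z(\zeta)\in\Gamma$. The support function $h$ of $\W$ is differentiable in $\mathcal C$, with $\nabla h(\zeta)=z(\zeta)$.

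Since $c$ is continuous and $z(\zeta)\in\partial\W$, we have $z(\zeta)\cdot e=c(e)$ for some unit vector $e$. This $e$ is an outer normal at $z(\zeta)$, so $e=\zeta/|\zeta|$. Hence $c=h$ in $\mathcal C$.

Take $\xi\in\mathcal C\cap\Z^N$, and $q\in\Z^N$ not parallel to $\xi$. By (ii), $c(\ell\xi+q)=z(\xi)\cdot(\ell\xi+q)$ for large $\ell$. Then $\ell\xi+q$ is a second normal direction at $z(\xi)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stair}]
Part (i) is Proposition~\ref{quant} for $g^{\mu_-}\prec g^\mu\prec g^{\mu_+}$. It implies, for every $g$, that no irrational value is taken twice. Positivity, continuity and monotonicity follow from Proposition~\ref{shape}.

For the medium $g^\mu$, the bound $M$ can be replaced by $M\mu/d$. The constant $\delta_0$ in Lemma~\ref{basic}(i) does not depend on $\mu$, as its proof shows. By that lemma, $X^+$ advances by at most $1$ in any time interval of length $\delta_0d/(M\mu)$. Hence $c_\mu(\xi)=O(\mu)$ as $\mu\to0$.

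For primitive $\xi$, $r\in\Q$ and an integer $m\ge1$, let $\mathcal O_{\xi,r,m}$ be the set of $g\in\G$ that satisfy one of the following:
\begin{itemize}
\item $c_\mu(\xi)\ne r$ for all $\mu\in[1/m,m]$;
\item for some $\mu>0$, $g^\mu\in\mathcal L_\xi$ and $c_\mu(\xi)=r$.
\end{itemize}
Both conditions are open, and $\mathcal O_{\xi,r,m}$ is dense by Lemma~\ref{tongue}. If $g$ lies in all these countably many sets, each rational value of $\mu\mapsto c_\mu(\xi)$ is taken on an open interval. This proves (ii).
\end{proof}

\section{Proof of Theorem~\ref{poly}}\label{sec6}

We build a medium in which growth is slow, except in small patches that travel with the velocities given by the vertices of $P$. The results of Sections~\ref{sec2} and \ref{sec3} hold for arbitrary periods, by rescaling.

\emph{Step 1: The medium.} After rescaling time, we may assume that the vertices $v_1,\dots,v_m$ of $P$ belong to $\Z^N$. We then take $\omega=L$. The polytope is the intersection of finitely many half-spaces $\{x\cdot\xi\le h\}$, where $\xi\in\Z^N$ and $h=\max_iv_i\cdot\xi\ge1$. Let $\Lambda$ be the largest of the lengths $|\xi|$, and put
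\[
\lambda=\frac d{\mu_0},\qquad M=\frac2\lambda,\qquad\eta=\frac1{16\lambda},\qquad\kappa=\frac1{4d\Lambda},\qquad\alpha=\frac1{32d\Lambda^2}.
\]
By parabolic scaling, the speed of the homogeneous medium $g_A(s)=A(\frac12-\lambda s)$ is proportional to $\sqrt A$. Fix $A\ge\alpha$ so that $P$ lies in the interior of its spreading shape.

We shall choose first $r$ small and then $L$ large. Let $\beta:\R^N\to[0,1]$ be smooth and $\Z^N$-periodic, equal to $1$ on $B_{r/2}$, and zero at distance at least $r$ from $\Z^N$. Define
\[
a(t,x)=\alpha+A\sum_{i=1}^m\beta\Big(\frac{x-tv_i}L\Big).
\]
This function is $L$-periodic in every variable. After the normalization of Section~\ref{sec2}, it is enough to prove \eqref{bounded} for all $g\in\G$ with
\[
|g(t,x,s)-a(t,x)(1-\lambda s)|\le\alpha/2\quad\text{for }0\le s\le M .
\]
Both $g$ and $g_A$ satisfy \eqref{const} with $a_0=\alpha/4$, so they share the radius $R_0$ of Lemma~\ref{basic}. Let $u$ be a spreading solution with compactly supported initial value. Its support stays bounded on bounded time intervals. Also $u\le M$ after a finite time, because $g\le-\alpha/2$ for $s\ge M$.

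\emph{Step 2: The outer inclusion.} Fix one of the pairs $(\xi,h)$, and put $h_i=v_i\cdot\xi\le h$. Choose $V\ge h$ with
\[
\kappa V/\Lambda\ge d\kappa^2+2\alpha+mA .
\]
Let $b(\tau,y)$ be a smooth function with values in $[h-\frac12,V]$ such that
\[
b=V\ \text{ if }\min_i\operatorname{dist}(y-\tau h_i,\Z)\le2r\Lambda,\qquad
b=h-\tfrac12\ \text{ if }\min_i\operatorname{dist}(y-\tau h_i,\Z)\ge3r\Lambda .
\]
Let $y(\tau)$ solve $y'=b(\tau,y)$ with $y(0)=3/4$. We claim that
\begin{equation}\label{ode}
y(\tau)-h\tau=\tfrac34-\tfrac\tau2+O(r)\quad\text{for }0\le\tau\le1 .
\end{equation}

Assume that $3r\Lambda<1/8$. As long as $y-h\tau\in[\frac18,\frac78]$, the indices with $h_i=h$ play no role. If $h_i\le h-1$, then $y-\tau h_i$ increases at a rate between $\frac12$ and $V+|h_i|$. It therefore spends a total time $O(r)$ within distance $3r\Lambda$ of $\Z$. This gives \eqref{ode} up to the first time at which $y-h\tau$ leaves $[\frac18,\frac78]$. For small $r$, \eqref{ode} shows that there is no such time in $[0,1]$. We fix $r$ so small that, in addition, $y(1)\le h+\frac12$ for each pair $(\xi,h)$.

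Now use the barrier \eqref{barrier} with $e=\xi/|\xi|$ and $\rho(t)=Ly(t/L)/|\xi|$, where $L$ satisfies $\kappa^{-1}\log(1+M)\le rL$. If the layer in \eqref{barriercond} contains a point with $a>\alpha$, then $b=V$, and \eqref{barriercond} holds by the choice of $V$. Otherwise $g(t,x,0)\le2\alpha$ in the layer, and \eqref{barriercond} holds because
\[
\kappa\rho'-d\kappa^2\ge\frac{\kappa}{2\Lambda}-d\kappa^2=2\alpha .
\]

At $t=0$ the barrier equals $M$ on $\{x\cdot\xi\le L/2\}$. At $t=L$ it vanishes on $\{x\cdot\xi\ge L/2+hL\}$. Since $hL=\xi\cdot Lv_i$ for some $i$, periodicity allows us to repeat the comparison on successive intervals of length $L$. Starting from a suitable translate of the barrier, we obtain $\Omega(t)\subset\{x\cdot\xi\le ht+C\}$. Intersecting over the pairs $(\xi,h)$ gives the outer inclusion in \eqref{bounded}.

\emph{Step 3: The inner inclusion.} Let $U$ be the solution for $g_A$ with initial value $\eta\one_{B_{R_0}}$. Then $U\le1/(2\lambda)$. By Lemma~\ref{basic}(iii) and the proof of Proposition~\ref{shape}, there is $T_*>0$ such that
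\[
U(T_*,\cdot)\ge\eta\quad\text{on }B_{R_0}(T_*v_i),\qquad i=1,\dots,m.
\]
For $0\le t\le T_*$, the support of $U$ lies in some ball $B_{R_*}$. Take $L$ to be a multiple of $T_*$, as large as required in Step 2, with $rL/2\ge R_*+T_*\max_i|v_i|$.

For $k\in\Z^N$ and $\ell\in\Z$, the function
\[
U(t-\ell T_*,\,x-\ell T_*v_i-Lk),\qquad\ell T_*\le t\le(\ell+1)T_*,
\]
is supported where $a\ge A$. There $g\ge g_A$ for $s\le1/(2\lambda)$, so this function is a subsolution for $g$. Consequently, if $u\ge\eta$ on $B_{R_0}(Lk)$ at a time $t\in L\Z$, then $u\ge\eta$ on each ball $B_{R_0}(L(k+v_i))$ at time $t+L$.

Since $u$ spreads, $u\ge\eta$ on $B_{R_0}$ at some time $t_0\in L\Z$. At time $t_0+\ell L$ we therefore have $u\ge\eta$ on the balls of radius $R_0$ with centers
\[
L(n_1v_1+\dots+n_mv_m),\qquad n_i\in\Z,\quad n_i\ge0,\quad n_1+\dots+n_m=\ell .
\]
Every point of $\ell LP$ lies within a distance independent of $\ell$ from one of these centers. By Lemma~\ref{basic}(ii) and (iii), $\ell LP\subset\Omega(t_0+\ell L+C)$ for all $\ell\ge0$. This proves \eqref{bounded}, and $\W=P$ follows from Proposition~\ref{shape}.\qed

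\end{document}
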